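\documentclass[12pt]{article}
\usepackage{a4}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\cro{\operatorname{cr}}
\newcommand\TT{{\mathbb T}}
\newcommand\CC{{\mathcal C}}
\newcommand\qbin[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title{Closed curves on orientable surfaces\\ with few intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Balla, Filakovsk\'y, Kielak, Kr\'al' and Schlomberg [arXiv:2412.18002] found the largest number of non-homotopic primitive closed curves on the torus that pairwise intersect at most $k$ times. We consider all compact orientable surfaces with Euler characteristic $\chi<0$, and allow each curve to intersect itself at most $k$ times. We show that the maximum is $\exp\bigl((\pi+o(1))\sqrt{|\chi|k}\bigr)$.

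The proof rests on an exact product formula that counts multicurves with given normal coordinates by their number of self-intersections. The formula also yields the sharp constants in the crossing inequality of Hubard, de Mesmay and Parlier and in the count of curve types of Aougab and Souto, and the exact growth rate of the number of closed geodesics of length at most $L$ with at most $\varepsilon L^2$ self-intersections.
\end{abstract}

\section{Introduction}

How many homotopy classes of closed curves fit on a surface if only a bounded number of intersections is allowed? The answer is known exactly for the torus. We determine the asymptotics of its logarithm for every compact orientable surface of negative Euler characteristic, and we obtain the leading constants in three related problems.

By a \emph{curve} on a surface $\Sigma$ we mean a free homotopy class of unoriented closed curves that is neither trivial nor a proper power. A \emph{multicurve} is a finite multiset of curves. Its \emph{crossing number} $\cro(\Gamma)$ is the least number of double points in a generic drawing of $\Gamma$, and $i(\alpha,\beta)$ denotes the geometric intersection number of curves $\alpha$ and $\beta$. Let $M(\Sigma,k)$ be the largest size of a set of curves such that $\cro(\alpha)\le k$ for each member $\alpha$ and $i(\alpha,\beta)\le k$ for any two distinct members.

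The version in which all curves must be simple goes back to Juvan, Malni\v c and Mohar~\cite{JuvMM96}; see~\cite{AouG25,Gre19,Prz15} for its dependence on the genus. On the torus every curve is simple, so the two versions agree. There, Aougab and Gaster~\cite{AouG23} proved that $M(\TT^2,k)\le k+O(\sqrt k\log k)$, and Balla et al.~\cite{BalFKKS} computed $M(\TT^2,k)$ for all $k$.

If $\chi<0$, self-intersections make the growth much faster. Pach, Tardos and T\'oth~\cite{PacTT22} raised the question for based loops in a punctured plane. It follows from the work of Aougab and Souto~\cite{AouS18} and of Hubard, de Mesmay and Parlier~\cite{HubMP} that $\log M(\Sigma,k)$ has order $\sqrt k$, but their upper and lower estimates differ by a constant factor. Our main result closes this gap. Throughout the paper, $\Sigma$ is a compact connected orientable surface, possibly with boundary, with Euler characteristic $\chi<0$, and logarithms are natural.

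\begin{theorem}\label{thm:main}
As $k\to\infty$, it holds that $\log M(\Sigma,k)=(\pi+o(1))\sqrt{|\chi|k}$.
\end{theorem}

It was shown in~\cite{HubMP} that $m$ distinct curves have $\Omega((m\log m)^2/|\chi|)$ crossings when $m$ is large; see~\cite{BaaJP26} for the regime where $m$ is polynomial in the genus. We deduce the upper bound in Theorem~\ref{thm:main} from the sharp form of this inequality.

\begin{theorem}\label{thm:crossing}
As $m\to\infty$, the least crossing number of a set of $m$ distinct curves on $\Sigma$ is
\[(1+o(1))\,\frac{(m\log m)^2}{2\pi^2|\chi|}.\]
\end{theorem}

Both theorems come from an identity that is exact for every number of crossings. Let $G$ be a connected trivalent ribbon graph, e.g., a spine of a surface with boundary. Each multicurve in the thickening of $G$ is represented uniquely by closed non-backtracking walks. Its \emph{weight} $w_e$ on an edge $e$ is the number of times that these walks traverse $e$. A \emph{corner} is an unordered pair of half-edges at a common vertex. If the three half-edges at a vertex have weights $w_1$, $w_2$ and $w_3$, then the corner $c$ formed by the first two is traversed $a_c=(w_1+w_2-w_3)/2$ times. We call a vector $w$ \emph{admissible} if all $a_c$ are non-negative integers. We write $[n]!=\prod_{j=1}^n(1+q+\cdots+q^{j-1})$.

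\begin{theorem}\label{thm:exact}
For every trivalent ribbon graph $G$ and every admissible $w$,
\[\sum_{\Gamma\text{ with weights }w}q^{\cro(\Gamma)}=\frac{\prod_{\text{edges }e}\,[w_e]!}{\prod_{\text{corners }c}\,[a_c]!}.\]
In particular, if $a_c\ge k$ for all $c$, then the number of multicurves with weights $w$ and crossing number $k$ equals the number of $3|\chi(G)|$-tuples of integer partitions of total size $k$.
\end{theorem}

At $q=0$, this is the classical fact that normal coordinates determine a simple multicurve. The second statement explains the constant $\pi$ above: it is the one in the Hardy--Ramanujan formula for the number of partitions.

\subsection{Counting curves with few self-intersections}

Two curves have the same \emph{type} if a homeomorphism of $\Sigma$ takes one to the other. Let $T(\Sigma,k)$ be the number of types of curves with crossing number at most $k$. Aougab and Souto~\cite{AouS18} placed $\log T(\Sigma,k)$ between two different constant multiples of $\sqrt{|\chi|k}$.

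\begin{theorem}\label{thm:types}
As $k\to\infty$, it holds that $\log T(\Sigma,k)=(\pi+o(1))\sqrt{2|\chi|k}$.
\end{theorem}

Now give $\Sigma$ a hyperbolic metric with geodesic boundary. For fixed $k$, the number of closed geodesics of length at most $L$ with $k$ self-intersections grows polynomially in $L$, by the work of Mirzakhani and of Erlandsson and Souto; see~\cite{ErlS22}. Bounds that allow $k$ to grow with $L$ were given by Sapir~\cite{Sap16} and recently by Parlier~\cite{Par26}, who estimated the exponential growth rate for $k=\varepsilon L^2$. For combinatorial length, Chas and Lalley~\cite{ChaL12} found the limit distribution of the number of self-intersections, and Chas, McMullen and Phillips~\cite{ChaMP19} obtained exact counts of almost simple curves on the pair of pants.

\begin{theorem}\label{thm:length}
There is a constant $C$, depending on the hyperbolic surface $\Sigma$, such that for all $L\ge1$ and $k\ge0$, the number of multicurves of length at most $L$ and crossing number at most $k$ is at most
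\[(CL)^{18|\chi|}\,e^{\pi\sqrt{2|\chi|k}}.\]
If $\Sigma$ is closed and $\varepsilon>0$, then the number of curves, and also the number of multicurves, of length at most $L$ and crossing number at most $\varepsilon L^2$ is $e^{(h+o(1))L}$, where
\[h=\min\bigl\{1,\pi\sqrt{2|\chi|\varepsilon}\bigr\}.\]
\end{theorem}

\noindent Note that the rate $h$ does not depend on the metric.

\subsection{Overview of the proof}

In Section~\ref{sec:prelim}, we recall how crossings are read off from walks in a ribbon graph, following Cohen and Lustig~\cite{CohL87}. In Section~\ref{sec:exact}, we prove Theorem~\ref{thm:exact} by revealing how often a multicurve contains each path, one length at a time. Each step consists of independent choices of $2\times2$ matrices, and the $q$-Vandermonde identity sums over them. Analyzing a word through the two-sided extensions of its factors is a standard method~\cite{Cas97}. The closest relative of the formula that we know of is the bijection of Gessel and Reutenauer~\cite{GesR93} between words and multisets of primitive necklaces.

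A closed surface has no spine, and puncturing it would change $\chi$ and spoil the constant. In Section~\ref{sec:closed}, we avoid this loss by using Dehn twists to move all short curves onto one train track. Section~\ref{sec:bound} contains two lemmas that prepare a family of curves for a random sampling argument, as in the usual proof of the crossing lemma.

The lower bounds are constructed in Section~\ref{sec:construction}. On closed surfaces one could instead use random geodesics, as in~\cite{AouS18}; Theorem~\ref{thm:exact} lets us treat all surfaces together. The theorems are assembled in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

We fix a hyperbolic metric with geodesic boundary on $\Sigma$ and write $\ell(\Gamma)$ for the total length of the geodesics representing $\Gamma$. Unless stated otherwise, constants depend only on this metric and on the graphs fixed below.

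We use the following standard description of crossing numbers~\cite{CohL87,FreHS82}. Lift all components of $\Gamma$ to the universal cover, treating repeated components separately. Two lifts are \emph{linked} if their four ends are distinct and alternate at infinity. Then $\cro(\Gamma)$ is the number of orbits of unordered linked pairs under the deck group. In particular, with the convention $i(\gamma,\gamma)=2\cro(\gamma)$, it holds that $\cro(\Gamma)=\frac12\sum_{\alpha,\beta\in\Gamma}i(\alpha,\beta)$.

Let $G$ be a connected trivalent ribbon graph. It has $2|\chi(G)|$ vertices, $3|\chi(G)|$ edges and $6|\chi(G)|$ corners. A \emph{path} is a non-empty walk without backtracking; it may repeat edges. At each vertex a path turns left or right, which we denote by $+$ and $-$. Curves in $G$, i.e., in its thickening, correspond to closed paths that are not proper powers, up to rotation and reversal. We write $|\gamma|$ for the number of edges of the closed path $\gamma$. No path is equal to its reverse, and no closed path is a rotation of its reverse, since the center of such a symmetry would be a backtrack or an edge equal to its reverse.

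For a multicurve $\Gamma$ and a path $u$, let $n_\Gamma(u)$ be the number of occurrences of $u$ in $\Gamma$. Here each component is taken with both orientations, and an occurrence may wrap around its component. Thus $n_\Gamma$ is invariant under reversal, and its values on paths of lengths one and two are the numbers $w_e$ and $a_c$.

For a function $n$ on paths and $s,t\in\{+,-\}$, let $n_{st}(u)$ be its value on the path obtained by adding an edge at each end of $u$ so that the turn into $u$ is $s$ and the turn out of $u$ is $t$. Let $P_j$ contain one path from each pair of mutually reverse paths of length $j$. We define
\begin{align*}
c_j(n)&=\sum_{u\in P_j}n_{+-}(u)\,n_{-+}(u),\\
B_j(n,n')&=\sum_{u\in P_1\cup\cdots\cup P_j}\bigl(n_{+-}(u)\,n'_{-+}(u)+n_{-+}(u)\,n'_{+-}(u)\bigr).
\end{align*}
For functions invariant under reversal, the summands do not change when $u$ is reversed.

\begin{proposition}\label{prop:cross}
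Every multicurve $\Gamma$ in $G$ satisfies $\cro(\Gamma)=\sum_{j\ge1}c_j(n_\Gamma)$. Any curves $\alpha$ and $\beta$ in $G$, possibly equal, satisfy the following for every $j\ge0$:
\[B_j(n_\alpha,n_\beta)\le i(\alpha,\beta)\le B_j(n_\alpha,n_\beta)+\frac{|\alpha||\beta|}{j+1}.\]
\end{proposition}

\begin{proof}
The lifts are periodic lines in a planar trivalent tree. Disjoint lines are not linked. Lines with a common vertex share an edge, and periodic lines that share a ray coincide. Hence two different lines that meet share exactly a finite path $u$. They are linked if and only if the turns into and out of $u$ are $+-$ for one line and $-+$ for the other. So $c_j$ counts the orbits of linked pairs whose common path has length $j$, and $B_j$ counts the crossings of $\alpha$ and $\beta$ whose common path has length at most $j$.

A position on $\alpha$ and a position on $\beta$ that lie over the same edge of $G$ determine a pair of lifts with a marked common edge, up to the deck group. A crossing with a common path of length $t$ accounts for $t$ such pairs of positions. Therefore at most $|\alpha||\beta|/(j+1)$ crossings have $t>j$.
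\end{proof}

\section{Multicurves with given weights}\label{sec:exact}

We write $\qbin{n}{r}=[n]!/([r]!\,[n-r]!)$. Recall from~\cite{And76} that this is the generating function of partitions that fit in an $r\times(n-r)$ box, and that the $q$-Vandermonde identity reads
\[\qbin{r+r'}{s}=\sum_x\qbin{r}{x}\qbin{r'}{s-x}q^{(r-x)(s-x)}.\]
Equivalently, if $r_++r_-=s_++s_-=n$, then
\begin{equation}\label{eq:vand}
[n]!=\sum_{(x_{st})}q^{x_{+-}x_{-+}}\,\frac{[r_+]!\,[r_-]!\,[s_+]!\,[s_-]!}{[x_{++}]!\,[x_{+-}]!\,[x_{-+}]!\,[x_{--}]!},
\end{equation}
where the sum runs over all non-negative integer $2\times2$ matrices with row sums $r_+,r_-$ and column sums $s_+,s_-$.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
A \emph{table of depth $d$} is a function $n$ from paths of length at most $d$ to non-negative integers that has two properties: it is invariant under reversal, and its value on each path of length less than $d$ is the sum of its values on the two one-edge continuations of that path. By symmetry, the same holds for the two one-edge extensions at the start. The admissible vector $w$ with its corner weights is a table of depth two. For a table $n$, set $\Phi_j=\prod_{u\in P_j}[n(u)]!$. We need to show that the sum in the theorem equals $\Phi_1/\Phi_2$.

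Consider a table of depth $j+1$, where $j\ge1$. Every path of length $j+2$ has a unique middle part of length $j$, and no path is its own reverse. Extending the table to depth $j+2$ therefore amounts to choosing a matrix $(n_{st}(u))$ independently for each $u\in P_j$. The only constraint is that its row and column sums are the given values on the four one-edge extensions of $u$.

Multiply the identities \eqref{eq:vand} over all $u\in P_j$. Up to reversal, each path of length $j+2$ appears once as an entry. Each path of length $j+1$ appears twice as a row or column sum, once for each of its two ends. We obtain $\Phi_j=\sum q^{c_j(n)}\Phi_{j+1}^2/\Phi_{j+2}$, i.e.,
\[\frac{\Phi_j}{\Phi_{j+1}}=\sum_n q^{c_j(n)}\,\frac{\Phi_{j+1}}{\Phi_{j+2}},\]
where the sum runs over all extensions to depth $j+2$. By induction, it holds for every $d\ge1$ that
\begin{equation}\label{eq:iterate}
\frac{\Phi_1}{\Phi_2}=\sum_n q^{c_1(n)+\cdots+c_d(n)}\,\frac{\Phi_{d+1}}{\Phi_{d+2}},
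\end{equation}
where the sum runs over all tables of depth $d+2$ that extend $w$.

We may assume that $W=\sum_e w_e$ is positive, and we take $d=2W$. Call a path \emph{used} if $n$ is positive on it, and let $s_j$ be the number of used paths of length $j$. The values of $n$ on paths of any one length sum to $2W$, so $1\le s_1\le s_2\le\cdots\le 2W$. If $s_j=s_{j+1}$, then every used path of length $j$ has exactly one used extension at each end. Its matrix then has a single non-zero entry, so $c_j(n)=0$ and $s_{j+2}=s_{j+1}$. It follows that $s_j=s_{j+1}$ for all $j\ge d$ within the depth of the table. In particular, $\Phi_{d+1}=\Phi_{d+2}$ in every term of \eqref{eq:iterate}.

Consider the map that continues a used path of length $d$ by its unique used edge and deletes its first edge. This map permutes the used paths of length $d$ and preserves $n$. Each cycle of the permutation spells a closed path that is not a proper power, and reversal groups the cycles into pairs. Taking one curve for each pair, with the multiplicity given by $n$, we get a multicurve whose table is $n$.

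Conversely, let $\Gamma$ have weights $w$. The previous two paragraphs apply to $n_\Gamma$ at every depth. Hence each used path of length $d$ determines the whole periodic walk containing it, the construction recovers $\Gamma$, and $c_j(n_\Gamma)=0$ for $j\ge d$. So the tables in \eqref{eq:iterate} are in bijection with the multicurves with weights $w$, and the exponent of $q$ is $\cro(\Gamma)$ by Proposition~\ref{prop:cross}. This proves the formula.

Finally, $\sum_e w_e=\sum_c a_c$, so each $[n]!$ in the formula can be replaced with $\prod_{j\le n}(1-q^j)$. If all $a_c$, and hence all $w_e$, are at least $k$, then the result agrees up to degree $k$ with $\prod_{j\ge1}(1-q^j)^{-3|\chi(G)|}$.
\end{proof}

Each half-edge lies in two corners. We call it \emph{branching} for $w$ if both have positive weight.

\begin{lemma}\label{lm:count}
If at most $6r$ half-edges are branching for $w$, then at most $e^{\pi\sqrt{2rk}}$ multicurves have weights $w$ and crossing number at most $k$.
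\end{lemma}

\begin{proof}
Let $Z(q)$ be the polynomial in Theorem~\ref{thm:exact}. If a half-edge of $e$ lies in the corners $c$ and $c'$, then $w_e=a_c+a_{c'}$. Every edge and every corner has two half-edges, so
\[Z(q)^2=\prod_{\text{half-edges}}\qbin{a_c+a_{c'}}{a_c}.\]
A factor is equal to one unless its half-edge is branching. For $q=e^{-t}$ with $t>0$, every factor is at most
\[\prod_{j\ge1}\frac1{1-e^{-tj}}=\exp\Bigl(\sum_{j\ge1}\frac{1}{j(e^{tj}-1)}\Bigr)\le\exp\Bigl(\frac{\pi^2}{6t}\Bigr).\]
The number in question is thus at most $e^{tk}Z(e^{-t})\le\exp(tk+\pi^2r/(2t))$, and the infimum of this over $t$ is $e^{\pi\sqrt{2rk}}$.
\end{proof}

\section{Closed surfaces}\label{sec:closed}

The next lemma provides a substitute for a spine. Its graph is a train track in which the cusps are the forbidden corners.

\begin{lemma}\label{lm:track}
There exist a trivalent graph $G\subset\Sigma$ with at most $9|\chi|$ edges, a set of \emph{forbidden} corners of $G$, and a constant $C$ with the following properties.
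\begin{enumerate}
\item Exactly $6|\chi|$ half-edges lie in no forbidden corner.
\item For every $L\ge1$ there is a homeomorphism $\varphi$ of $\Sigma$ such that, whenever $\ell(\gamma)\le L$, the curve $\varphi(\gamma)$ is represented by a closed path in $G$ of length at most $CL\,\ell(\gamma)$ that avoids the forbidden corners.
\item Every multicurve on $\Sigma$ that is represented by closed paths avoiding the forbidden corners has the same crossing number in $G$ as in $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Sigma$ has boundary, take a trivalent spine, forbid nothing, and let $\varphi$ be the identity. From now on, $\Sigma$ is closed.

Cut $\Sigma$ into pairs of pants and each of these into two hexagons, so that the seams match across the cuffs. The cuffs and seams form a $4$-regular graph with $3|\chi|$ vertices. Its dual is a tiling of $\Sigma$ by $3|\chi|$ squares with six squares around each vertex. Make them Euclidean unit squares with the cuffs horizontal and the seams vertical. The squares are glued by translations and half-turns, so slopes are well defined, and every vertex has cone angle $3\pi$.

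Cut each square along its diagonal of negative slope, and let $G$ be the dual graph of the resulting $6|\chi|$ triangles. In each triangle, forbid the corner of $G$ that corresponds to the right angle. The first property holds, since only the half-edges crossing the diagonals lie in no forbidden corner. A walk is a path avoiding the forbidden corners exactly when it crosses diagonals and sides of squares alternately; we call such paths \emph{legal}.

For the second property we use Thurston's construction~\cite{Thu88}. The squares form horizontal cylinders of height one, and also vertical cylinders of width one. Let $b$ be a common multiple of all their circumferences. Shearing the cylinders gives homeomorphisms $\varphi_1$ and $\varphi_2$ that fix the vertices and are affine elsewhere, with derivatives $(x,y)\mapsto(x+by,y)$ and $(x,y)\mapsto(x,y+bx)$.

A curve $\gamma$ with $\ell(\gamma)\le L$ has a geodesic representative in the flat metric, of length $O(\ell(\gamma))$. We may assume that it passes through a vertex, by sliding it to the boundary of a flat cylinder if needed. It then consists of straight segments between vertices, and consecutive segments make an angle of at least $\pi$ on both sides. Each segment has an integer displacement $\pm(x,y)$ with $|x|=O(L)$.

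Choose $m=O(L)$ that exceeds this bound on $|x|$, and set $\varphi=\varphi_2\varphi_1^m$. After applying $\varphi_1^m$, each segment is horizontal or has positive finite slope. After applying $\varphi_2$, all segments have positive finite slope. Affine maps preserve the condition on the angles, and the total flat length is now $O(L\,\ell(\gamma))$.

A segment of positive slope starts and ends in right angles of triangles. It crosses diagonals and sides alternately, beginning and ending with a diagonal. There are three right angles around a vertex, and any two of them are separated on one side by exactly two acute angles. Consecutive segments use different right angles, since the angle between them is at least $\pi$. Divert the curve off the vertex through the two acute angles between them, so that it crosses a side, a diagonal and a side. The result is a legal closed path of length $O(L\,\ell(\gamma))$.

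For the third property, let $\widetilde G$ be the preimage of $G$ in the universal cover of $\Sigma$. We claim that no simple cycle in $\widetilde G$ is a union of at most two legal paths. Assign the angle $0$ to forbidden corners and $\pi$ to the others. The angles at each vertex sum to $2\pi$, and a legal path has angle $\pi$ on both sides at each inner vertex. Each face has three forbidden corners, so its curvature $2\pi-\sum(\pi-\text{angle})$ is $-\pi$. If a cycle as above enclosed $f\ge1$ faces, the combinatorial Gauss--Bonnet formula would give $2\pi\le-f\pi+2\pi$. This proves the claim.

Hence legal closed paths lift to embedded lines in $\widetilde G$, and two such lines have connected intersection. By Proposition~\ref{prop:cross}, each crossing in $G$ gives two lines in $\widetilde G$ that share a finite path and exchange sides along it. They do not meet anywhere else. If they had a common end, they would have the same axis and be invariant under a common non-trivial deck transformation, which is impossible as their intersection is finite and non-empty. So they are linked. The two lines determine their common path, so different crossings in $G$ give different orbits of linked pairs. The crossing number in $G$ is therefore at most that in $\Sigma$. The opposite inequality holds because the thickening of $G$ lies in $\Sigma$.
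\end{proof}

\begin{lemma}\label{lm:upper}
For $L\ge1$, at most $(CL)^{18|\chi|}e^{\pi\sqrt{2|\chi|k}}$ multicurves on $\Sigma$ have length at most $L$ and crossing number at most $k$, where $C$ is a constant.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:track}, choosing one closed path for each curve of length at most $L$. This maps the multicurves in question injectively to multicurves in $G$ with the same crossing number and with weights $O(L^2)$. There are at most $(CL)^{18|\chi|}$ possible weight vectors. The forbidden corners have weight zero, so Lemma~\ref{lm:count} applies to each vector with $r=|\chi|$.
\end{proof}

\section{Bounding lengths and self-intersections}\label{sec:bound}

We first show that a multicurve with few crossings can be made short. Stronger bounds are available if the metric may vary~\cite{AouS18}, but the following simple one suffices.

\begin{lemma}\label{lm:short}
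For every multicurve $\Gamma$ with $m$ components, there is a homeomorphism $\varphi$ of $\Sigma$ such that $\ell(\varphi(\Gamma))=O(\cro(\Gamma)+m)$.
\end{lemma}

\begin{proof}
Collapse each boundary component to a marked point. View an optimal drawing of $\Gamma$ as a graph, with one vertex added on each component that has no crossings. This graph has at most $2\cro(\Gamma)+m$ edges. Add edges between its vertices until every face is a disc with at most one marked point. Form the dual graph, using the marked points as vertices of their faces, and delete the edges dual to a spanning tree. The remaining graph $K$ has an open disc as its complement and crosses $\Gamma$ at most $2\cro(\Gamma)+m$ times.

Repeatedly delete unmarked vertices of degree one from $K$, and suppress unmarked vertices of degree two. The number of edges of $K$ is now bounded in terms of $\Sigma$, so a homeomorphism $\varphi$ takes $K$ to one of finitely many fixed graphs. This graph cuts $\varphi(\Gamma)$ into at most $2\cro(\Gamma)+m$ arcs in a polygon. Each arc can be homotoped to one of finitely many arcs joining midpoints of sides, and the bound follows.
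\end{proof}

We next show that only few curves of a family can have many self-intersections, because such curves must also cross each other often.

\begin{lemma}\label{lm:self}
Fix a trivalent ribbon graph $G$. Let $F$ be a set of curves in $G$, each of length at most $\Lambda\ge2$, and let $K>0$. The number of $\gamma\in F$ with $\cro(\gamma)>K$ is
\[O\Bigl(\log^2\Lambda+\sqrt{\cro(F)\log^3\Lambda\,/K}\Bigr).\]
\end{lemma}

\begin{proof}
A \emph{strand} at a directed edge $e$ is an occurrence of $e$ in a curve of $F$ taken with either orientation. Its \emph{past} is the infinite sequence of the turns made before $e$, read backwards. Order the pasts lexicographically, with $+$ before $-$. Two strands at $e$ form an \emph{inversion} if their pasts differ, the one with the smaller past turns $-$ after $e$, and the other turns $+$. Inversions at $e$ are exactly the pairs of occurrences with turns $+-$ and $-+$ on a common path ending with $e$. By Proposition~\ref{prop:cross}, each crossing gives two inversions, one at each end of its common path, and every inversion arises in this way.

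If $\cro(\gamma)>K$, then the strands of $\gamma$ at some edge $e$ form $\Omega(K)$ inversions. List those that turn $-$ in increasing order of their pasts, and let $b_r$ be the number of inversions involving the $r$-th of them. Since $r\le\Lambda$ and $\sum_r b_r=\Omega(K)$, some $r$ satisfies $rb_r=\Omega(K/\log\Lambda)$. Set $r_\gamma=r$ and $b_\gamma=b_r$, and let $p_\gamma$ be the past of the $r$-th strand. Then $\gamma$ has at least $r_\gamma$ strands at $e$ that turn $-$ and have past at most $p_\gamma$, and $b_\gamma$ strands that turn $+$ and have past greater than $p_\gamma$.

Divide these curves into $O(\log^2\Lambda)$ classes according to $e$, $\lfloor\log_2r_\gamma\rfloor$ and $\lfloor\log_2b_\gamma\rfloor$. If $\alpha\ne\beta$ lie in the same class and $p_\alpha\le p_\beta$, then they form at least $r_\alpha b_\beta\ge r_\beta b_\beta/2$ inversions. Hence $i(\alpha,\beta)=\Omega(K/\log\Lambda)$. The sizes $z$ of the non-empty classes thus satisfy $\sum(z-1)^2=O(\cro(F)\log\Lambda/K)$, and the Cauchy--Schwarz inequality finishes the proof.
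\end{proof}

\section{Construction}\label{sec:construction}

In this section, $\Sigma$ has non-empty boundary and $G$ is a trivalent spine with $E=3|\chi|$ edges. We call a curve \emph{rich} if it contains every path of length three.

\begin{lemma}\label{lm:family}
For every $\varepsilon>0$ and all sufficiently large $k$, there is a set $\CC$ of at least $\exp\bigl((\pi\sqrt{2|\chi|}-\varepsilon)\sqrt k\bigr)$ rich curves, each of length $O_\varepsilon(\sqrt k)$, such that $i(\alpha,\beta)\le(2+\varepsilon)k$ for all $\alpha,\beta\in\CC$, including $\alpha=\beta$.
\end{lemma}

\begin{proof}
We choose a large constant $R$, then a large integer $j$, and then let $k$ be large. We first find many short multicurves, then make them uniform, and finally turn each into a single curve.

Set $N=\lfloor k/E\rfloor$, $u=\lceil R\sqrt N\rceil$ and $v=\lceil\sqrt N/R\rceil$. By the Hardy--Ramanujan formula~\cite{And76}, $N$ has $\exp\bigl((\pi\sqrt{2/3}+o(1))\sqrt N\bigr)$ partitions. From each of them delete the rows longer than $u$, and then the columns longer than $u$. What remains fits in a $u\times u$ box, and each deletion removes a partition of size at most $N$ with at most $v$ parts. Such partitions correspond to the non-negative integer solutions of $x_1+2x_2+\cdots+vx_v\le N$. Comparing with the volume of a simplex, their number is at most
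\[\frac{(N+v^2)^v}{(v!)^2}\le\bigl(e^2(R^2+1)\bigr)^v.\]
Hence, for large $R$, at least $\exp\bigl((\pi\sqrt{2/3}-\varepsilon/(3E))\sqrt N\bigr)$ partitions of size at most $N$ fit in the box.

Give every edge of $G$ the weight $2u$, so that every corner has weight $u$. The polynomial in Theorem~\ref{thm:exact} is then $\qbin{2u}{u}^E$. So there are at least $\exp\bigl((\pi\sqrt{2|\chi|}-\varepsilon/2)\sqrt k\bigr)$ multicurves with crossing number at most $k$ and total length $L=2uE=O(R\sqrt k)$.

Delete from each multicurve all components of length less than $j^3$. There are only $O_j(1)$ such curves, so this map is at most $L^{O_j(1)}$-to-one. Losing another factor of $L^{O_j(1)}$, we keep only multicurves $\Gamma$ for which $n_\Gamma$ agrees with one function $n$ on all paths of length at most $j+2$. Each remaining $\Gamma$ has at most $L/j^3$ components, and $B_j(n,n)\le2k$ by Proposition~\ref{prop:cross}.

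In a connected trivalent graph, any directed edge can be reached from any other by a path. So we can fix a closed path $\zeta$, written as a linear word, that contains every path of length three. Write each component of $\Gamma$ as a linear word starting with some directed edge $e$. Insert it into the first half of $\zeta\zeta$, directly before an occurrence of $e$ in $\zeta$. This creates no backtracking, and we obtain a closed path $W_\Gamma$ of length at most $2L$. It is a power of a rich curve $\gamma_\Gamma$. Let $\CC$ be the set of these curves.

To recover $\Gamma$ from $\gamma_\Gamma$, it is enough to know the exponent, orientation and starting point of $W_\Gamma$, and the sets of first and last positions of the inserted words. The number of possibilities is at most
\[8L^2\Bigl(\sum_{t\le L/j^3}\binom{2L}{t}\Bigr)^2=8L^2\exp\Bigl(O\Bigl(\frac{L\log j}{j^3}\Bigr)\Bigr).\]
For large $j$, the set $\CC$ therefore has the required size.

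Let $t\le j+2$. All but at most $4|\zeta|+2tL/j^3=O(L/j^2)$ occurrences of paths of length $t$ in $W_\Gamma$ lie inside a single inserted word, and those are also occurrences in $\Gamma$. So $n_{\gamma_\Gamma}$ is at most $n$ plus a non-negative function whose values on paths of length $t$ sum to $O(L/j^2)$. The values of $n$ on these paths sum to at most $2L$. Summing over the $j$ relevant lengths, we get $B_j(n_\alpha,n_\beta)\le B_j(n,n)+O(L^2/j)$ for all $\alpha,\beta\in\CC$. Proposition~\ref{prop:cross} now yields
\[i(\alpha,\beta)\le2k+O(L^2/j)=2k+O(R^2k/j),\]
which is at most $(2+\varepsilon)k$ for large $j$.
\end{proof}

To count types, we need to know that few of these curves have the same type.

\begin{lemma}\label{lm:rich}
A rich curve has positive intersection number with every simple curve that is not parallel to the boundary. For $\Lambda\ge2$, at most $\Lambda^{O(1)}$ rich curves of length at most $\Lambda$ have any one type.
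\end{lemma}

\begin{proof}
Let $\mu$ be a simple curve that is not parallel to the boundary. It makes turns in both directions. Consider a maximal subpath of $\mu$ whose inner turns are all $+$. It follows a boundary component of $G$, with some period $p\le2E$. If it had length $p+t$ with $t\ge1$, then its first $t$ edges and its last $t$ edges would be occurrences of the same path with turns $-+$ and $+-$. This is impossible, as $\cro(\mu)=0$. The same holds for the other direction, so $\mu$ changes its direction of turning at least $|\mu|/(2E)$ times. For a rich curve $\gamma$, each change contributes at least one to $B_1(n_\mu,n_\gamma)$. Hence
\begin{equation}\label{eq:rich}
|\mu|\le2E\cdot i(\mu,\gamma),
\end{equation}
which proves the first statement.

Fix simple curves $\mu_1,\ldots,\mu_r$, not parallel to the boundary, that together fill $\Sigma$; for the pair of pants take $r=0$. By the Alexander method~\cite{FarM12}, the homeomorphisms that preserve each $\mu_t$ act on curves through a finite group. Suppose that $\gamma$ and $\varphi(\gamma)$ are rich and have length at most $\Lambda$. By \eqref{eq:rich} and Proposition~\ref{prop:cross} with $j=0$,
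\[|\varphi(\mu_t)|\le2E\cdot i(\varphi(\mu_t),\varphi(\gamma))=2E\cdot i(\mu_t,\gamma)=O(\Lambda).\]
A simple curve is determined by its weights. So there are $\Lambda^{O(1)}$ possibilities for the curves $\varphi(\mu_t)$, and hence for $\varphi(\gamma)$ when $\gamma$ is fixed.
\end{proof}

\section{Main results}\label{sec:main}

We first note that the construction also serves closed surfaces. If $\Sigma$ is closed, cut it along a non-separating simple curve $\alpha_0$ to get a surface $\Sigma_0$ with the same Euler characteristic. Rich curves on $\Sigma_0$ are not parallel to the boundary, so they remain primitive and distinct in $\Sigma$, and their intersection numbers do not increase.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:crossing}]
Lemma~\ref{lm:family}, applied with $\lfloor k/(2+\varepsilon)\rfloor$ in place of $k$, gives $\log M(\Sigma,k)\ge(\pi-o(1))\sqrt{|\chi|k}$. A set of $m$ curves satisfying the conditions in the definition of $M(\Sigma,k)$ has crossing number at most $m(m+1)k/2$. So the lower bound in Theorem~\ref{thm:main} implies the upper bound in Theorem~\ref{thm:crossing}, and the lower bound in Theorem~\ref{thm:crossing} implies the upper bound in Theorem~\ref{thm:main}. It remains to bound the crossing number $c$ of a set $F$ of $m$ distinct curves from below.

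We may assume that $c\le(m\log m)^2$ and, by Lemma~\ref{lm:short}, that $\ell(F)=O(m^3)$. Set $s=\lceil\log^6m\rceil$. Lemma~\ref{lm:track} transfers $F$ to a fixed ribbon graph, where the curves have length $m^{O(1)}$ and the same crossing numbers. By Lemma~\ref{lm:self} with $K=s$, all but $o(m)$ curves of $F$ have crossing number at most $s$. Let $F'$ be the set of these curves and let $m'=|F'|$.

A uniformly random $s$-element subset of $F'$ has expected crossing number at most $s^2(c/m'^2+1)$. By Markov's inequality, with probability at least $1/(s+1)$ its crossing number is at most $1+1/s$ times this value. These subsets are distinct multicurves of length $O(m^3)$, so Lemma~\ref{lm:upper} gives
\[\frac1{s+1}\binom{m'}{s}\le m^{O(1)}\exp\Bigl(\pi s\sqrt{2|\chi|(1+1/s)(c/m'^2+1)}\Bigr).\]
Take logarithms, use $\binom{m'}{s}\ge(m'/s)^s$, and divide by $s$. We obtain
\[(1-o(1))\log m\le\pi\sqrt{2|\chi|(c/m^2+1)},\]
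and so $c\ge(1-o(1))(m\log m)^2/(2\pi^2|\chi|)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
By Lemma~\ref{lm:short}, each type counted by $T(\Sigma,k)$ has a representative of length $O(k+1)$. Lemma~\ref{lm:upper} gives $T(\Sigma,k)\le k^{O(1)}e^{\pi\sqrt{2|\chi|k}}$ for $k\ge2$.

The curves from Lemma~\ref{lm:family} have crossing number at most $(1+\varepsilon/2)k$. If $\Sigma$ has boundary, then Lemma~\ref{lm:rich} shows that only $k^{O(1)}$ of them have any one type, and the lower bound follows.

Suppose that $\Sigma$ is closed, and let $\gamma$ be a rich curve on $\Sigma_0$. We claim that $\alpha_0$ is the only simple curve on $\Sigma$ that has intersection number zero with $\gamma$. By Lemma~\ref{lm:rich}, any other such curve would cross $\alpha_0$, and its geodesic representative would contain an essential simple arc in $\Sigma_0$ disjoint from that of $\gamma$. Take a regular neighborhood of this arc and of the boundary components that it meets. Since $\Sigma_0$ is not a pair of pants, the boundary of the neighborhood contains a simple curve that is not parallel to $\partial\Sigma_0$. This curve is disjoint from $\gamma$, contradicting Lemma~\ref{lm:rich}.

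Hence a homeomorphism of $\Sigma$ that takes one rich curve to another preserves $\alpha_0$, and the two curves have the same type in $\Sigma_0$. The lower bound for $\Sigma$ thus follows from that for $\Sigma_0$.
\end{proof}

For the last theorem we need two known facts about closed hyperbolic surfaces. By the prime geodesic theorem~\cite{Bus92}, the number of curves of length at most $T$ is $e^{(1+o(1))T}$. By a theorem of Lalley~\cite{Lal96}, for every $\delta>0$, all but a vanishing proportion of them have crossing number at most $(\kappa+\delta)T^2$. Here $\kappa=1/(2\pi^2|\chi|)$ is half of the self-intersection number of the Liouville current normalized to have length one~\cite{Bon88}.

\begin{proof}[Proof of Theorem~\ref{thm:length}]
The first statement is Lemma~\ref{lm:upper}, and it bounds the growth rate in the second by $\pi\sqrt{2|\chi|\varepsilon}$. By the prime geodesic theorem, $\prod_\gamma(1-e^{-s\ell(\gamma)})^{-1}$ converges for every $s>1$. So there are at most $e^{(1+o(1))L}$ multicurves of length at most $L$, and the growth rate is at most $h$.

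Conversely, let $0<\theta<h$ and $T=\theta L$. Then $T\le L$ and $\kappa\theta^2<\varepsilon$. By the two facts above, there are $e^{(\theta+o(1))L}$ curves of length at most $T$ with crossing number at most $\varepsilon L^2$. Letting $\theta$ tend to $h$ completes the proof.
\end{proof}

\section{Conclusion}

We illustrate Theorem~\ref{thm:exact} on the torus with one hole, whose spine has two vertices joined by three edges. For the weights $(4,2,2)$, the formula gives
\[\qbin42=1+q+2q^2+q^3+q^4.\]
In terms of standard generators $a$ and $b$, the six multicurves are
\[\{ab,ab\},\quad\{aabb\},\quad\{aab,b\},\quad\{abb,a\},\quad\{ab,a,b\},\quad\{a,a,b,b\},\]
and their crossing numbers are $0$, $1$, $2$, $2$, $3$ and $4$.

The constant in Theorem~\ref{thm:length} comes from partitions, with no input from hyperbolic geometry, yet the rate reaches $1$ precisely at Lalley's constant $\varepsilon=\kappa$. So on a closed surface, typical short geodesics of any hyperbolic metric attain the largest possible number of curves for their number of crossings, up to a factor $1+o(1)$ in the exponent.

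Our upper bound on $T(\Sigma,k)$ exceeds $e^{\pi\sqrt{2|\chi|k}}$ only by a polynomial factor, and it would be interesting to know whether the lower bound can be made equally precise. We have not treated non-orientable surfaces or the based loops of~\cite{PacTT22}. Our results also do not determine the size of the largest family of \emph{simple} curves on a surface with $\chi<0$, since the polynomial factors that we discard are the main term in that problem.

\begin{thebibliography}{99}
\bibitem{And76} G.~E. Andrews: The Theory of Partitions, Addison-Wesley, 1976.
\bibitem{AouG23} T. Aougab and J. Gaster: Curves on the torus intersecting at most $k$ times, Math. Proc. Cambridge Philos. Soc. 174 (2023), 569--584.
\bibitem{AouG25} T. Aougab and J. Gaster: From arcs to curves: quadratic growth of $1$-systems, arXiv:2508.05555.
\bibitem{AouS18} T. Aougab and J. Souto: Counting curve types, Amer. J. Math. 140 (2018), 1423--1441.
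\bibitem{BaaJP26} S. Baader, J. J\"org and H. Parlier: The crossing number of polynomial curve systems, arXiv:2601.20588.
\bibitem{BalFKKS} I. Balla, M. Filakovsk\'y, B. Kielak, D. Kr\'al' and N. Schlomberg: Curves on the torus with few intersections, arXiv:2412.18002.
\bibitem{Bon88} F. Bonahon: The geometry of Teichm\"uller space via geodesic currents, Invent. Math. 92 (1988), 139--162.
\bibitem{Bus92} P. Buser: Geometry and Spectra of Compact Riemann Surfaces, Birkh\"auser, 1992.
\bibitem{Cas97} J. Cassaigne: Complexit\'e et facteurs sp\'eciaux, Bull. Belg. Math. Soc. Simon Stevin 4 (1997), 67--88.
\bibitem{ChaL12} M. Chas and S.~P. Lalley: Self-intersections in combinatorial topology: statistical structure, Invent. Math. 188 (2012), 429--463.
\bibitem{ChaMP19} M. Chas, C.~T. McMullen and A. Phillips: Almost simple geodesics on the triply-punctured sphere, Math. Z. 291 (2019), 1175--1196.
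\bibitem{CohL87} M. Cohen and M. Lustig: Paths of geodesics and geometric intersection numbers I, in: Combinatorial Group Theory and Topology, Ann. of Math. Stud. 111, Princeton University Press, 1987, 479--500.
\bibitem{ErlS22} V. Erlandsson and J. Souto: Mirzakhani's Curve Counting and Geodesic Currents, Birkh\"auser, 2022.
\bibitem{FarM12} B. Farb and D. Margalit: A Primer on Mapping Class Groups, Princeton University Press, 2012.
\bibitem{FreHS82} M. Freedman, J. Hass and P. Scott: Closed geodesics on surfaces, Bull. London Math. Soc. 14 (1982), 385--391.
\bibitem{GesR93} I.~M. Gessel and C. Reutenauer: Counting permutations with given cycle structure and descent set, J. Combin. Theory Ser. A 64 (1993), 189--215.
\bibitem{Gre19} J.~E. Greene: On loops intersecting at most once, Geom. Funct. Anal. 29 (2019), 1828--1843.
\bibitem{HubMP} A. Hubard, A. de Mesmay and H. Parlier: Crossing number inequalities for curves on surfaces, preprint, 2025.
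\bibitem{JuvMM96} M. Juvan, A. Malni\v c and B. Mohar: Systems of curves on surfaces, J. Combin. Theory Ser. B 68 (1996), 7--22.
\bibitem{Lal96} S.~P. Lalley: Self-intersections of closed geodesics on a negatively curved surface: statistical regularities, in: Convergence in Ergodic Theory and Probability, de Gruyter, 1996, 263--272.
\bibitem{PacTT22} J. Pach, G. Tardos and G. T\'oth: Crossings between non-homotopic edges, J. Combin. Theory Ser. B 156 (2022), 389--404.
\bibitem{Par26} H. Parlier: Counting curves with bounded intersection, arXiv:2610.32723.
\bibitem{Prz15} P. Przytycki: Arcs intersecting at most once, Geom. Funct. Anal. 25 (2015), 658--670.
\bibitem{Sap16} J. Sapir: Bounds on the number of non-simple closed geodesics on a surface, arXiv:1505.07171.
\bibitem{Thu88} W.~P. Thurston: On the geometry and dynamics of diffeomorphisms of surfaces, Bull. Amer. Math. Soc. 19 (1988), 417--431.
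\end{thebibliography}

\end{document}
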